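\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{Que}[dfn]{Question}
\newtheorem{Cor}[dfn]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[dfn]{Remark}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}_c(\mathbb{D})}

\begin{document}

\title[Zero entropy and integrable approximation]{Zero entropy and integrable approximation from the viewpoint of ECH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katok asked whether a low-dimensional conservative system with zero topological entropy must be a limit of integrable systems. Bramham obtained an approximation of this kind for irrational pseudo-rotations of the disk. We answer the question affirmatively, in Hofer's metric, for all compactly supported area-preserving diffeomorphisms of the disk. We also answer it, in the $C^{0}$-topology on contact forms, for all Reeb flows on rational homology three-spheres. No non-degeneracy is assumed. The proof uses the spectrum of embedded contact homology to find a global surface of section whose return time is almost constant.
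\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $Y$ be a closed connected three-manifold with a contact form $\lambda$, and put $\xi=\ker\lambda$. We write $R$ for the Reeb vector field and $\phi^{t}$ for its flow. The flow preserves $\vol=\lambda\wedge d\lambda$. We call $Y$ a rational homology sphere if $H_{1}(Y;\mathbb{Q})=0$.

Let $(\mathbb{D},\omega)$ be the closed disk of area one. We write $\Ham$ for the group of area-preserving diffeomorphisms of $\mathbb{D}$ which are the identity near the boundary. Maps and forms are $C^{\infty}$ throughout.

\begin{dfn}
A Reeb flow, or an element of $\Ham$, is called integrable if it preserves a non-constant Morse--Bott function.
\end{dfn}
For Reeb flows this is the Bott-integrability of \cite{GHS}.

\begin{dfn}
The Hofer distance $d_{H}(f,g)$ of $f,g\in\Ham$ is the infimum of $\int_{0}^{1}(\max H_{t}-\min H_{t})\,dt$ over the Hamiltonians $H$ which vanish near $\partial\mathbb{D}$ and generate $f^{-1}g$.
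\end{dfn}
The counterpart of $d_H$ for two contact forms $\lambda$ and $e^{u}\lambda$ is $\max|u|$.

Integrable systems have zero topological entropy. The converse is false, as the ergodic examples of Anosov and Katok show \cite{AK}. Those examples are, however, constructed as limits of integrable maps. This led to the following question, in which ``low dimensions'' means two for maps and three for flows (see \cite{BrH,Br}).

\begin{Que}[Katok]\label{katok}
In low dimensions, is every conservative system with zero topological entropy a limit of integrable systems?
\end{Que}

The question leaves the topology open. The closest earlier positive result that we know is the following.

\begin{them}\cite{Br}\label{bramham}
Every smooth irrational pseudo-rotation of the disk is a $C^{0}$-limit of periodic diffeomorphisms, which need not preserve area.
\end{them}

Franks and Handel \cite{FH}, and Le Calvez and Tal \cite{LT}, proved structure theorems for maps of zero entropy in genus zero. One cannot replace ``integrable'' by ``autonomous'' in Question \ref{katok}, either in the $C^{0}$-topology \cite{BK} or in Hofer's metric \cite{Kh}. In Hofer's metric the assumption on the entropy is necessary.

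\begin{them}\cite{AM}\label{am}
Topological entropy is lower semicontinuous on $(\Ham,d_{H})$.
\end{them}

For Reeb flows, Colin, Dehornoy and Rechtman \cite{CDR} showed that a non-degenerate flow of zero entropy has a rational global surface of section, and that the underlying manifold is a graph manifold. Such surfaces also exist for generic contact forms \cite{CM,CDHR}. These results do not compare the given flow with an integrable one.

We share a theme with the work of Shibata \cite{S}. For dynamically convex forms on $L(p,p-1)$, he finds the binding of a global surface of section at the bottom of the $U$-tower in embedded contact homology (ECH). He then estimates the area of the page by the first ECH spectrum. Like him, we use ECH to find a global surface of section, in our case through the asymptotics of the spectrum. This gives enough control on the surface of section to deform $\lambda$ to a model determined by the monodromy.

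\subsection{Main results}

\begin{them}\label{main}
\leavevmode
\begin{itemize}
\item[(A).] Let $\lambda$ be a contact form on a rational homology sphere $Y$ whose Reeb flow has zero topological entropy. Then there are smooth functions $u_{n}$ on $Y$, converging uniformly to $0$, such that the Reeb flow of every $e^{u_{n}}\lambda$ is integrable.
\item[(B).] Let $f\in\Ham$ have zero topological entropy. Then there are integrable $f_{n}\in\Ham$ with $d_{H}(f_{n},f)\to0$.
\end{itemize}
\end{them}

\begin{rem}
\leavevmode
\begin{itemize}
\item[(1).] There is no hypothesis on the periodic orbits. In contrast with Theorem \ref{bramham}, every map of zero entropy is allowed and the approximating maps preserve area.
\item[(2).] The mode of convergence differs from that of Theorem \ref{bramham}. We do not prove that $f_{n}\to f$ uniformly, and we leave that version of Question \ref{katok} open.
\item[(3).] We need $H_{1}(Y;\mathbb{Q})=0$ to know that the closed two-forms attached to invariant measures are exact. The case $b_{1}(Y)>0$ is not treated.
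\end{itemize}
\end{rem}

\begin{Cor}\label{cor1}
The closure of the set of integrable maps in $(\Ham,d_{H})$ is exactly the set of maps of zero topological entropy.
\end{Cor}
\begin{proof}[\bf Proof of Corollary \ref{cor1}]
An ergodic measure of an integrable map is carried by a fixed point or by an invariant finite graph in a level set of the integral. Homeomorphisms of finite graphs have zero entropy, so integrable maps have zero entropy. By Theorem \ref{am}, so do their limits. The converse is Theorem \ref{main} (B).
\end{proof}

Applying Theorem \ref{main} (A) to the three-sphere gives the following.

\begin{Cor}
If the characteristic flow of a smooth star-shaped hypersurface in $\mathbb{R}^{4}$ has zero topological entropy, then the hypersurface is a Hausdorff limit of smooth star-shaped hypersurfaces with integrable characteristic flow.
\end{Cor}

\subsection{Idea and outline of this paper}
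We look for a link $K$ of closed Reeb orbits and a closed one-form $\alpha_{0}$ on $Y\setminus K$, positive on the meridians, such that $\alpha_{0}(R)$ is uniformly close to $1$. If the periods of $\alpha_0$ are rational, its leaves are global surfaces of section with almost constant return time. There are two steps.
\begin{itemize}
\item[(1).] If there is no such pair $(K,\alpha_{0})$, the Hahn--Banach theorem gives two invariant measures. The first has more mass than the second, but it links no closed orbit more than the second does. We inflate $\lambda$ along each of them. The ECH spectra of the two resulting forms give a contradiction.
\item[(2).] Given $(K,\alpha_{0})$, we move almost all the transverse area into thin tubes around $K$. After that, the return map outside the tubes can be replaced by any other representative of its mapping class. Both operations change $\lambda$ by a small conformal factor. If the entropy is zero, there is an integrable representative.
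\end{itemize}

Several ingredients come from earlier work. The passage from invariant measures to sections is due to Schwartzman, Fried and Sullivan (see \cite{Hr}), and it was applied to Reeb flows in \cite{CDHR}. Differentiating the ECH Weyl law is the method of Irie \cite{Ir}. The comparison of action with linking appears in \cite{H2,BHS}. Inflation is due to Lalonde and McDuff \cite{LM}.

Section 2 collects the facts that we use. Section 3 carries out step (1). We prove Theorem \ref{main} (A) in Section 4 and Theorem \ref{main} (B) in Section 5. In Section 6 we prove Theorem \ref{balls}, a ball packing statement which is used in Section 3.

\section{Preliminaries}

\subsection{Deformations of one-forms}
Let $\lambda_{s}$, $s\in[0,1]$, be a smooth family of contact forms with Reeb fields $R_{s}$, and write $\dot\lambda_s=\partial_s\lambda_s$. Gray's theorem gives an isotopy $\Psi_{s}$, generated by a vector field in $\ker\lambda_{s}$, such that
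\begin{equation}\label{gray}
\Psi_{s}^{*}\lambda_{s}=e^{u_{s}}\lambda_{0},\qquad u_{0}=0,\qquad \partial_{s}u_{s}=\dot\lambda_{s}(R_{s})\circ\Psi_{s}.
\end{equation}
Suppose that $\dot\lambda_{s}(R_{s})>0$, and regard the family as one form on $(0,1)\times Y$. Its differential is symplectic, and we call this symplectic manifold the \emph{trace} of the family. By (\ref{gray}), it is isomorphic to the region of the symplectization between $\lambda_{0}$ and $e^{u_{1}}\lambda_{0}$.

We also need a version for $N=\mathbb{D}\times\mathbb{R}/\mathbb{Z}$. Let $t$ be the second coordinate.

\begin{lem}\label{moser}
Let $\lambda_{s}$ be one-forms on $N$, independent of $s$ near $\partial N$, such that $d\lambda_{s}$ is positive on the disks $\{t=\mathrm{const}\}$. Suppose that $d\lambda_{0}=\omega+dH\wedge dt$, where $H$ vanishes near $\partial N$ and generates $f$. Let $X_{s}$ span $\ker d\lambda_{s}$, with $dt(X_{s})=1$. Then the return map of $X_{1}$ is smoothly conjugate to some $f'\in\Ham$ with
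\[
d_{H}(f,f')\leq2\int_{0}^{1}\max|\dot\lambda_{s}(X_{s})|\,ds.
\]
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{moser}]
There is a unique vector field $S_{s}$ tangent to the disks such that $\iota_{S_{s}}d\lambda_{s}+\dot\lambda_{s}$ vanishes on them. Evaluating on $X_s$ shows that this form equals $\dot\lambda_{s}(X_{s})\,dt$. The flow $\Psi_s$ of $S_{s}$ therefore satisfies
\[
\Psi_{1}^{*}d\lambda_{1}=\omega+d(H+G)\wedge dt,\qquad G=\int_{0}^{1}\dot\lambda_{s}(X_{s})\circ\Psi_{s}\,ds.
\]
Let $f'$ be the map generated by $H+G$.
\end{proof}

\subsection{The ECH spectrum of a rational homology sphere}
Let $Y$ be a rational homology sphere. We take $\mathrm{ECH}(Y,\xi,0)$ with coefficients in $\mathbb{Z}/2$, graded by the ECH index relative to the empty set. By \cite{T,KM}, for large $k$ there is exactly one non-zero class $\sigma_{k}$ of degree $2k$ or $2k+1$, and $U\sigma_{k+1}=\sigma_{k}$. Let $c_{k}(\lambda)$ be the spectral number of $\sigma_{k}$ defined in \cite{H1}. It is invariant under diffeomorphisms, monotone under multiplication of $\lambda$ by functions $\geq1$, and homogeneous of degree one.

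We write $B(a)\subset\mathbb{C}^{2}$ for the ball $\{\pi|z|^{2}\leq a\}$, which has volume $a^{2}/2$. For a finite disjoint union $\mathcal{B}=\coprod B(a_{i})$, put $S(\mathcal{B})=\sum a_{i}^{2}$, and let $c_l(\mathcal{B})$ be its ECH capacities.

\begin{prp}\label{ech}
\leavevmode
\begin{itemize}
\item[(1).] If $\lambda$ is non-degenerate, then $c_{k}(\lambda)$ is a finite sum of periods of closed orbits.
\item[(2).] $c_{k}(\lambda)^{2}/2k\to\int_{Y}\lambda\wedge d\lambda$ and $c_{l}(\mathcal{B})^{2}/2l\to S(\mathcal{B})$ as $k,l\to\infty$.
\item[(3).] Suppose that $\dot\lambda_s(R_s)>0$ and that $\mathcal{B}$ embeds symplectically in the trace of $\lambda_s$. Then
\[
c_{k+l}(\lambda_{1})\geq c_{k}(\lambda_{0})+c_{l}(\mathcal{B}).
\]
\end{itemize}
\end{prp}
For (1) and the second limit in (2), see \cite{H1}. The first limit in (2) is the Weyl law of \cite{CHR}. Statement (3) is the ball packing inequality of \cite[\S3]{CHR}, which comes from the compatibility of cobordism maps with $U$. It is written there for $\lambda_{0}$ a constant multiple of $\lambda_{1}$, but the proof uses only that the trace is diffeomorphic to a product.

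\begin{lem}\label{deriv}
Let $\lambda_{t}$, $t\in[0,1]$, be a smooth family of contact forms with $c_{k}(\lambda_{t})<L$. Suppose that every closed orbit $\gamma$ of every $\lambda_{t}$ with period at most $L$ satisfies $\int_{\gamma}\dot\lambda_{t}<m\int_{\gamma}\lambda_{t}$. Then $c_{k}(\lambda_{1})\leq e^{m}c_{k}(\lambda_{0})$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{deriv}]
This is Irie's argument \cite{Ir}. By the Arzel\`a--Ascoli theorem, the hypotheses survive a $C^{\infty}$-small perturbation of the family. So we may assume that $\lambda_{t}$ is non-degenerate for almost every $t$. By (\ref{gray}), the function $c(t)=c_{k}(\lambda_{t})$ is Lipschitz.

Near a non-degenerate parameter, the sums of periods below $L$ are given by finitely many smooth functions of $t$. If $c$ is differentiable at that parameter, it is tangent to one of these functions. The derivative of the period of $\gamma$ is $\int_{\gamma}\dot\lambda_{t}$. Hence $c'\leq mc$ almost everywhere.
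\end{proof}

\section{Behavior of invariant measures and the ECH spectrum}

In this section $\lambda$ is any contact form on a rational homology sphere $Y$, and $V=\int_{Y}\vol$. Let $\mathcal{M}$ be the set of invariant Borel probability measures. A simple closed orbit $\gamma$ has a period $T_{\gamma}$ and defines a measure $\mu_{\gamma}\in\mathcal{M}$. We fix $0<\eps<1/4$ and a Riemannian metric for which $R$ is a unit normal to $\xi$.

We first explain how to spread a measure in the directions transverse to the flow. Let $r$ be the norm function on the total space of $\xi$. The restriction of $\xi$ to a trajectory $t\mapsto\phi^{t}(y)$ is a three-manifold, which we call a \emph{leaf}. Define a map from the leaf to $Y$ by $E_{y}(t,z)=\exp_{\phi^{t}(y)}z$. There are $t_{*},r_{*}>0$ such that every $E_{y}$ is an embedding on $\{|t|\leq t_{*},\,r\leq r_{*}\}$. We use it to pass between objects on the leaf and objects on $Y$, and we add a subscript $y$ when this is needed.

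Fix a function $\chi\geq0$ of integral one with support in $(-t_{*},t_{*})$, and put $C_{0}=\max\chi$. For $\mu\in\mathcal{M}$ and a form $\varpi$ on $\xi$ supported in $\{r<r_{*}\}$, define a form on $Y$ by
\[
\langle\varpi\rangle_{\mu}=\int_{Y}(E_{y})_{*}(\chi(t)\varpi)\,d\mu(y).
\]
Its value at $x$ is the integral of $\varpi_{y}(x)$ against the measure $dm_{x}(y)=\chi(t_{y}(x))\,d\mu(y)$, whose mass is at most $C_{0}$. Since $\mu$ is invariant, a small translation of $\chi$ does not change $\langle dt\wedge\varpi\rangle_{\mu}$. So the term containing $\chi'$ disappears when we differentiate, and
\[
d\langle\varpi\rangle_{\mu}=\langle d\varpi\rangle_{\mu}.
\]

\begin{lem}\label{angular}
There is a one-form $\psi$ on $\xi\setminus0$, pulled back from the circle bundle of rays, with the following properties. It is closed on each leaf. It is positive on each fibre circle, with integral one. Finally, $|\psi_y(R)|\leq\eps/C_{0}$ wherever $r_y$ is sufficiently small.
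\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{angular}]
A connection form $\psi^{0}$ has the first two properties. Let $\Phi^{t}$ be the linearized flow on the circle bundle, with generator $\tilde R$. The average $\psi^{1}=T^{-1}\int_{0}^{T}(\Phi^{t})^{*}\psi^{0}\,dt$ has these two properties as well.

Two rays at the same point turn, during time $T$, by amounts which differ by less than one turn. So $\psi^{1}(\tilde R)$ differs by at most $1/T$ from its mean $\rho$ over the fibre. Put $\psi=\psi^{1}-\rho\lambda$. This is closed on leaves, where $\rho\lambda$ is a function of $t$ times $dt$.

On a leaf, $R$ is tangent to the zero section. In polar coordinates it extends smoothly to $r=0$, with value $\tilde R$. Hence $|\psi_y(R)|\leq1/T+O(r_y)$ uniformly in $y$. Take $T=2C_{0}/\eps$.
\end{proof}

Define a vector field $Z$ on the leaves, away from $r=0$, by $dt(Z)=1$ and $dr(Z)=\psi(Z)=0$. There are $0<r_{0}<r_{*}$ and $C_{1}\geq 1$ such that, for $0<r\leq r_{0}$,
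\begin{equation}\label{basic}
|\psi(R)|\leq\eps/C_{0},\qquad|\psi|\leq C_{1}/r,\qquad|Z-R|\leq C_{1}r\leq\eps.
\end{equation}

Let $b$ be a non-decreasing function which equals $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$. Put $b_{\delta}=b(r/\delta)$. On a leaf, $db_{\delta}\wedge\psi$ is the contraction of $Z$ with the non-negative three-form $dt\wedge db_{\delta}\wedge\psi$. Thus the closed two-form $\langle db_{\delta}\wedge\psi\rangle_{\mu}$ is a superposition of the directions $Z_{y}$ with total weight one.

Let $\eta^{\mu}$ be the coexact primitive of $\langle db_{r_{0}}\wedge\psi\rangle_{\mu}$, and put $h^{\mu}=\eta^{\mu}(R)$. The map $\mu\mapsto h^{\mu}$ is continuous from the weak topology to $C^{0}(Y)$. We abbreviate $h^{\mu_{\gamma}}$ to $h^{\gamma}$. Since $\int h^{\mu}\vol=\int\eta^\mu\wedge d\lambda=\int\lambda\wedge d\eta^{\mu}$, the last inequality in (\ref{basic}) gives
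\begin{equation}\label{mean}
\Bigl|\int_{Y}h^{\mu}\,\vol-1\Bigr|\leq\eps.
\end{equation}

\begin{lem}\label{cone}
Let $\mu_{1},\dots,\mu_{n}\in\mathcal{M}$. There are a constant $C_{2}$ and, for small $\delta>0$, smooth one-forms $\eta_{1,\delta},\dots,\eta_{n,\delta}$ with the following properties. Call $v\in T_{x}Y$ \emph{admissible} if
\[
\lambda(v)=1,\qquad|v-R|\leq C_{2}\delta,\qquad|\eta_{i,\delta}(v)-h^{\mu_{i}}(x)|\leq2\eps\quad\text{for all }i.
\]
\begin{itemize}
\item[(1).] $R$ is admissible, and $d\eta_{i,\delta}=\iota_{W_i}\vol$, where $W_i$ is at each point a non-negative multiple of an admissible vector.
\item[(2).] $\lambda\wedge d\eta_{i,\delta}\to\mu_{i}$ weakly as $\delta\to0$.
\item[(3).] On each compact disk transverse to $R$, the integral of $|\eta_{i,\delta}|$ is bounded independently of $\delta$.
\end{itemize}
\end{lem}
The admissible vectors at a point form a convex set.

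\begin{proof}[\bf Proof of Lemma \ref{cone}]
We treat the closed orbits of large mass at a larger scale than the rest of the measure. Choose $Q\geq\max(1,8C_{0}C_{1}^{2}/\eps)$. Let $\Gamma$ be a finite union of closed orbits such that every other orbit has mass less than $\eps/(8C_{0}C_{1}^{2}Q)$ for each $\mu_{i}$. For $\mu=\mu_{i}$, let $\mu^{\Gamma}$ and $\mu'$ be the restrictions to $\Gamma$ and to its complement. Put
\begin{equation}\label{eta}
\eta_{i,\delta}=\eta^{\mu}+\langle(b_{Q\delta}-b_{r_{0}})\psi\rangle_{\mu^{\Gamma}}+\langle(b_{\delta}-b_{r_{0}})\psi\rangle_{\mu'}.
\end{equation}
Then $d\eta_{i,\delta}=\langle db_{Q\delta}\wedge\psi\rangle_{\mu^{\Gamma}}+\langle db_{\delta}\wedge\psi\rangle_{\mu'}$, which gives (2). Statement (3) holds because $1/r_{y}$ is integrable on a transverse disk, uniformly in $y$.

The vector $W_i(x)$ is a non-negative superposition of vectors of two kinds:
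\begin{itemize}
\item[(a)] $Z_{y}(x)$ with $r_{y}(x)\leq\delta$;
\item[(b)] $Z_{y}(x)$ with $y\in\Gamma$ and $r_{y}(x)\leq Q\delta$.
\end{itemize}
Let $v$ be such a vector, or $R(x)$. Then $|v-R|\leq C_{1}Q\delta$. For (1), it suffices to show that the last two terms of (\ref{eta}), evaluated on $v$, add up to at most $3\eps/2+o(1)$ in absolute value. Here $o(1)$ refers to $\delta\to0$ and is uniform in $x$. By (\ref{basic}), for $\delta'=\delta$ or $Q\delta$,
\[
|(b_{\delta'}-b_{r_{0}})\psi_{y}(v)|\leq\frac{\eps}{C_{0}}+\frac{C_{1}|v-R|}{\max(r_{y},\delta'/2)}.
\]
The first summand contributes at most $\eps$ in total. We estimate the second.

For $\mu'$, with associated measure $m'_x$, it contributes at most
\[
C_{1}^{2}Q\bigl(2m'_{x}\{r_{y}\leq\sqrt{\delta}\}+C_{0}\sqrt{\delta}\bigr).
\]
The set in braces shrinks to an orbit segment through $x$. By compactness of $Y$ and the choice of $\Gamma$, this is at most $\eps/4+o(1)$.

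For $\mu^{\Gamma}$, suppose first that $v$ is $R(x)$ or of kind (a). Then the contribution is at most $2C_{0}C_{1}^{2}/Q\leq\eps/4$. Suppose now that $v$ is of kind (b). Then $x$ is close to exactly one local strand of $\Gamma$. For that strand $\psi_{y}(v)=0$, by the definition of $Z$. For the other strands $r_{y}(x)$ is bounded below independently of $\delta$, so they contribute $o(1)$. This proves (1).
\end{proof}

The next lemma is an approximate form of the symmetry of linking numbers.

\begin{lem}\label{sym}
For $\mu_{1},\mu_{2}\in\mathcal{M}$ we have $\bigl|\int h^{\mu_{1}}d\mu_{2}-\int h^{\mu_{2}}d\mu_{1}\bigr|\leq4\eps$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{sym}]
By Lemma \ref{cone} (1) and (2), the integral $\int\eta_{1,\delta}\wedge d\eta_{2,\delta}$ is within $2\eps+o(1)$ of $\int h^{\mu_{1}}d\mu_{2}$. By Stokes' theorem, this integral is symmetric in the two indices.
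\end{proof}

We shall apply the Weyl law to the forms $\lambda+\tau\eta_{i,\delta}$, which do not stay in a compact set as $\delta\to0$. The following theorem provides the uniformity that we need. It is proved in Section 6.

\begin{them}\label{balls}
Let $c>0$, and let $g$ be a positive continuous function on $Y$. For $n\in\mathbb{N}$, let $\lambda^{n}_{s}=(1-s)\lambda^{n}_{0}+s\lambda^{n}_{1}$, $s\in[0,1]$, be contact forms. Suppose that their Reeb fields are positive multiples of vector fields $v^{n}_{s}$, and that:
\begin{itemize}
\item[(1).] $v^{n}_{s}\to R$ uniformly as $n\to\infty$, and $(\lambda^{n}_{1}-\lambda^{n}_{0})(v^{n}_{s})\geq g$;
\item[(2).] on each compact disk transverse to $R$, oriented by $d\lambda$, we have $d\lambda^{n}_{s}\geq c\,d\lambda$ for large $n$, and the integral of $|\lambda^{n}_{1}-\lambda^{n}_{0}|$ is bounded independently of $n$.
\end{itemize}
Then for every $S<2c\int_{Y}g\,\vol$ there is a finite union of balls $\mathcal{B}$ with $S(\mathcal{B})\geq S$ which embeds symplectically in the trace of $\lambda^{n}_{s}$ for infinitely many $n$.
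\end{them}

\begin{prp}\label{key}
Let $\nu$ be an invariant signed measure of total variation one. If $\int h^{\gamma}d\nu\leq0$ for every simple closed orbit $\gamma$, then
\[
\nu(Y)\leq\eps_{1}:=(2+12V)\eps.
\]
\end{prp}
\begin{proof}[\bf Proof of Proposition \ref{key}]
Write $\nu=p_{1}\mu_{1}-p_{2}\mu_{2}$ with $\mu_{i}\in\mathcal{M}$, $p_{i}\geq0$ and $p_{1}+p_{2}=1$. Apply Lemma \ref{cone} to $\mu_1$ and $\mu_2$, and put
\[
\zeta_{i}=p_{i}\eta_{i,\delta},\qquad g_{i}=p_{i}h^{\mu_{i}},\qquad\Lambda=1+\max_{i}\max_Y|g_{i}|.
\]
Fix $0<\tau<1/(8\Lambda)$ and consider
\[
\lambda_{t}=\lambda+\tau\bigl((1-t)\zeta_{2}+t\zeta_{1}\bigr),\qquad t\in[0,1].
\]
The kernel of $d\lambda_{t}$ is spanned by an admissible vector field $v_{t}$, and $\lambda_{t}(v_{t})\geq7/8$. So $\lambda_{t}$ is a contact form. The same holds along the segment from $\lambda$ to $\lambda_{t}$, and (\ref{gray}) gives $c_{k}(\lambda_{t})<2c_{k}(\lambda)$. We compare $c_{k}(\lambda_{0})$ and $c_{k}(\lambda_{1})$ in two ways.

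\emph{Comparison by closed orbits.} Fix $k$ and let $\delta\to0$. Consider any sequence of closed orbits $\gamma'$ of the forms $\lambda_{t}$ with period at most $2c_{k}(\lambda)$. Since $v_{t}\to R$ uniformly, a subsequence converges to a cover of a simple closed orbit $\gamma$ of $R$. By Lemma \ref{sym},
\[
\int(g_{1}-g_{2})\,d\mu_{\gamma}\leq\int h^{\gamma}d\nu+4\eps\leq4\eps.
\]
Moreover $\dot\lambda_{t}(v_{t})\leq\tau(g_{1}-g_{2}+2\eps)$. So for small $\delta$ the time average of $\dot\lambda_{t}(v_{t})$ on each $\gamma'$ is less than $7\tau\eps$, and hence $\int_{\gamma'}\dot\lambda_{t}<8\tau\eps\int_{\gamma'}\lambda_{t}$. By Lemma \ref{deriv}, for each fixed $k$ and all sufficiently small $\delta$,
\begin{equation}\label{orbits}
c_{k}(\lambda_{1})\leq e^{8\tau\eps}c_{k}(\lambda_{0}).
\end{equation}

\emph{Comparison by volume.} Put $\lambda^{\pm}=(1\pm\tau\Lambda)\lambda$ and $V^{\pm}=(1\pm\tau\Lambda)^{2}V$. By Lemma \ref{cone}, Theorem \ref{balls} applies, with $c=1-\tau\Lambda$, to two families:
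\begin{itemize}
\item the segment from $\lambda^{-}$ to $\lambda_{1}$, with $g=\tau(\Lambda+g_{1}-2\eps)$;
\item the segment from $\lambda_{0}$ to $\lambda^{+}$, with $g=\tau(\Lambda-g_{2}-2\eps)$.
\end{itemize}
We obtain unions of balls $\mathcal{B}^{-}$ and $\mathcal{B}^{+}$ which embed in the respective traces for all $\delta$ in one sequence tending to $0$. Put $S^{\pm}=S(\mathcal{B}^{\pm})$ and $\eps'=(1+2V)\eps$. By (\ref{mean}) we can arrange that
\[
S^{-}=2\tau(\Lambda V+p_{1}-\eps')+O(\tau^{2}),\qquad S^{+}=2\tau(\Lambda V-p_{2}-\eps')+O(\tau^{2}),
\]
where the constants depend only on $\Lambda$ and $V$. Proposition \ref{ech} (3) gives
\[
c_{k}(\lambda_{1})\geq c_{k-l}(\lambda^{-})+c_{l}(\mathcal{B}^{-}),\qquad c_{k}(\lambda_{0})\leq c_{k+l'}(\lambda^{+})-c_{l'}(\mathcal{B}^{+}).
\]
The right sides do not depend on $\delta$. Take $l=\lfloor kS^{-}/(V^{-}+S^{-})\rfloor$ and $l'=\lfloor kS^{+}/(V^{+}-S^{+})\rfloor$. By Proposition \ref{ech} (2), there is one $k$ such that, for all $\delta$ in our sequence,
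\begin{align*}
c_{k}(\lambda_{1})^{2}/2k&\geq V^{-}+S^{-}-\tau^{2}=V+2\tau(p_{1}-\eps')+O(\tau^{2}),\\
c_{k}(\lambda_{0})^{2}/2k&\leq V^{+}-S^{+}+\tau^{2}=V+2\tau(p_{2}+\eps')+O(\tau^{2}).
\end{align*}
Now take $\delta$ so small that (\ref{orbits}) holds for this $k$. We get
\[
2\tau(p_{1}-p_{2})\leq4\tau\eps'+16\tau\eps V+O(\tau^{2}).
\]
Divide by $2\tau$ and let $\tau\to0$.
\end{proof}

\begin{lem}\label{hb}
Suppose that $\eps_{1}<1/4$. There are distinct simple closed orbits $\gamma_{1},\dots,\gamma_{m}$ with $m\geq1$, numbers $a_{j}>0$ and a function $u\in C^{\infty}(Y)$ such that
\begin{equation}\label{hbeq}
\Bigl|\sum_{j}a_{j}h^{\gamma_{j}}+du(R)-1\Bigr|<2\eps_{1}\quad\text{on }Y.
\end{equation}
Any such numbers satisfy $\sum a_{j}\leq2V$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{hb}]
The functions $\sum a_{j}h^{\gamma_{j}}+du(R)$ with $a_{j}\geq0$ form a convex cone in $C^{0}(Y)$. Suppose that its distance from the function $1$ is at least $2\eps_{1}$. The Hahn--Banach theorem gives a signed measure $\nu$ of total variation one which is non-positive on the cone and satisfies $\nu(Y)\geq2\eps_{1}$. It vanishes on all the functions $du(R)$, so it is invariant. This contradicts Proposition \ref{key}.

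Integrating (\ref{hbeq}) against $\vol$ and using (\ref{mean}) gives $0<\sum a_{j}\leq2V$.
\end{proof}

\section{Proof of Theorem \ref{main} (A)}

The theorem will follow from the next two propositions. The first does not involve the entropy. For a link $K$ of closed orbits, let $Y_{K}$ be the compact manifold obtained by replacing each component by the torus of its normal rays. The flow extends smoothly to $Y_K$ (see \cite{Hr}). Let $U_{\delta}=\{r\leq\delta\}$ be the union of the tubes around the components. In each tube, $r$, $\psi$ and $Z$ refer to the leaf over its core.

\begin{prp}\label{section}
For every $0<\eps_{2}<1/4$ there are a form $\psi$ as in Lemma \ref{angular}, a non-empty link $K=\bigcup\gamma_{j}$ of closed orbits, rational numbers $w_{j}>0$ and a closed one-form $\alpha_{0}$ on $Y_{K}$ with the following properties.
\begin{itemize}
\item[(1).] $|\alpha_{0}(R)-1|\leq\eps_{2}$, and $\alpha_{0}-w_{j}\psi$ extends smoothly over $\gamma_{j}$ in $Y$.
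\item[(2).] For small $\delta$, let $\alpha$ be the smooth form on $Y$ which equals $\alpha_{0}$ outside $U_{\delta}$ and $\alpha_{0}-w_{j}(1-b_{\delta})\psi$ in the tube around $\gamma_{j}$. Then $|\alpha(v)-1|\leq\eps_{2}$ for $v=R$ on $Y$, and for $v=Z/\lambda(Z)$ on $U_{\delta}\setminus K$.
\end{itemize}
\end{prp}

\begin{prp}\label{model}
Let $M$ be a compact oriented three-manifold with a fibration $\theta:M\to\mathbb{R}/\mathbb{Z}$ whose monodromy is isotopic to a diffeomorphism of zero topological entropy. Near $\partial M$, let $F$ be a function without critical points which is locally constant on $\partial M$, and let $\Omega$ be a closed two-form with
\begin{equation}\label{int}
d\theta\wedge\Omega>0,\qquad dF\wedge\Omega=0.
\end{equation}
Then the germs of $F$ and $\Omega$ along $\partial M$ extend to a Morse--Bott function and a closed two-form which satisfy (\ref{int}) on $M$.
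\end{prp}

The second condition in (\ref{int}) says that $F$ is constant along $\ker\Omega$.

\subsection{Proof of Proposition \ref{section}}
Choose $\eps$ with $2\eps_{1}+4V\eps\leq\eps_{2}$, and apply Lemma \ref{hb}. After a small change of the $a_{j}$, the numbers $w_{j}=a_{j}/T_{\gamma_{j}}$ are rational.

Apply Lemma \ref{cone} to the measures $\mu_{\gamma_{j}}$, taking $\Gamma=K$ in its proof, and rename $Q\delta$ as $\delta$. Formula (\ref{eta}) gives the form
\[
\alpha=du+\sum_{j}a_{j}\bigl(\eta^{\mu_{\gamma_{j}}}+\langle(b_{\delta}-b_{r_{0}})\psi\rangle_{\mu_{\gamma_{j}}}\bigr).
\]
The vectors $R$ and $Z/\lambda(Z)$ were shown there to be admissible. Hence $|\alpha(v)-1|\leq2\eps_{1}+2\eps\sum a_{j}\leq\eps_{2}$ for these vectors.

Define $\alpha_{0}$ by the same formula with $b_{\delta}$ replaced by $1$. Then $\alpha_{0}-\alpha$ equals $w_{j}(1-b_{\delta})\psi$ in the $j$-th tube and vanishes outside $U_\delta$. The form $d\alpha$ is supported in $U_{\delta}$, and $\delta$ is arbitrarily small. So $\alpha_{0}$ is closed and satisfies (1). \qed

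\subsection{Proof of Proposition \ref{model}}
A diffeomorphism of zero entropy has no pseudo-Anosov piece in its Nielsen--Thurston decomposition \cite{FLP}. So we may regard $M$, with its fibration, as the mapping torus of a diffeomorphism $g$ of the following kind. It permutes finitely many disjoint annuli, including collars of the boundary, and it has finite order on the closure $P$ of their complement. By doubling reducing curves, we may assume that no iterate of $g$ exchanges the two boundary circles of an annulus. Then the annuli sweep out pieces diffeomorphic to $T^{2}\times[0,1]$.

Choose a $g$-invariant area form on $P$. On the orbifold $P/g$, choose a Morse function which is locally constant and regular along the boundary, and whose lift equals $|z|^{2}$ near each point over a cone point. Its lift is an invariant Morse function on $P$. These define $\Omega$ and $F$ on the mapping torus of $P$.

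It remains to treat a piece $T^{2}\times[0,1]$, near whose ends $F$ and $\Omega$ are given. Choose a transverse coordinate $\varrho$ whose level tori are transverse to the fibres of $\theta$, and which agrees with $\pm F+\mathrm{const}$ near the ends. There we have $\Omega=d\varrho\wedge\vartheta_{\varrho}$, where $\vartheta_{\varrho}$ is a closed one-form on the level torus with $d\theta\wedge d\varrho\wedge\vartheta_{\varrho}>0$. On each level torus, the forms with these properties make up a non-empty convex set. So a partition of unity in $\varrho$ extends $\vartheta_{\varrho}$ across the piece, and $d\varrho\wedge\vartheta_\varrho$ is closed. Finally, extend $F$ as a Morse function of $\varrho$. \qed

\subsection{Completion of the proof}
Suppose that the Reeb flow has zero entropy. Take $K$, $\alpha_{0}$ and $\alpha$ from Proposition \ref{section}, with $\delta$ small.

The meridians generate $H_{1}(Y_{K};\mathbb{Q})$, so $\alpha_{0}$ has rational periods. Thus a positive multiple of $\alpha_{0}$ equals $d\theta$ for a map $\theta:Y_{K}\to\mathbb{R}/\mathbb{Z}$. Since $\alpha_{0}(R)>0$, this map is a fibration and each fibre is a cross-section of the flow. Invariant measures on the boundary tori have zero entropy. By the variational principle and Abramov's formula, the return map has zero topological entropy.

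Since $\alpha_{0}(Z)=\alpha(Z)>0$, the tori $\{r=\mathrm{const}\}$ in $U_{\delta}$ are transverse to the fibres. So $\theta$ restricts to a fibration of $M=Y\setminus\mathrm{int}\,U_{\delta}$ with the same monodromy class.

On a neighborhood of $U_{\delta}$ put
\begin{equation}\label{tube}
F=r^{2},\qquad\Omega=r\,dr\wedge\bigl(b_{\delta/2}\psi+(1-b_{\delta/2})\psi^{0}\bigr),
\end{equation}
where $\psi^{0}$ is a connection form. This two-form is smooth and closed, and its kernel is within $O(\delta)$ of $R$. For $r\geq\delta/2$ its kernel is spanned by $Z$. Extend $F$ and $\Omega$ over $M$ by Proposition \ref{model}, and write $\Omega=\iota_{X}\vol$. Then $F$ is a Morse--Bott integral of $X$. We note two further properties.
\begin{itemize}
\item The form $d\alpha$ is a non-negative multiple of $\Omega$ at each point. Indeed, it equals $w_{j}\,db_{\delta}\wedge\psi$ in the $j$-th tube and vanishes on $M$.
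\item We have $\alpha(X)>0$. On $M$ this is (\ref{int}). For $\delta/2\leq r\leq\delta$ it follows from $\alpha(Z)>0$. For $r\leq\delta/2$, the form $\alpha=\alpha_{0}-w_{j}\psi$ is smooth and independent of $\delta$, so it follows from $\alpha(R)\geq 3/4$.
\end{itemize}
Since $H^2(Y;\mathbb{R})=0$, we can choose $\beta$ with $d\beta=\Omega$. For small $\kappa>0$, consider the two segments
\begin{equation}\label{paths}
\lambda\ \longrightarrow\ (1-\kappa)\alpha+\kappa\lambda\ \longrightarrow\ (1-\kappa)\alpha+\kappa\beta.
\end{equation}

For a form $\lambda_{s}$ on the first segment, $\ker d\lambda_{s}$ is spanned by a convex combination $v$ of $R$ and $Z/\lambda(Z)$. We have $\lambda_{s}(v)\geq1-\eps_{2}$ and $|\dot\lambda_{s}(v)|\leq\eps_{2}$. So $\lambda_{s}$ is a contact form and $|\dot\lambda_{s}(R_{s})|\leq2\eps_{2}$.

For a form $\lambda_s$ on the second segment, $\ker d\lambda_s$ is spanned by a convex combination $v$ of $R$ and $X$. These vectors are bounded, and $\alpha(v)$ has a positive lower bound, both independently of $\kappa$. So for small $\kappa$ the form $\lambda_s$ is contact, and $|\dot\lambda_{s}(R_{s})|=O(\kappa)$.

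By (\ref{gray}), if $\kappa$ is small then a diffeomorphism pulls the last form in (\ref{paths}) back to $e^{u'}\lambda$ with $|u'|\leq3\eps_{2}$. The Reeb field of that last form is a positive multiple of $X$, so its flow is integrable. Since $\eps_{2}$ is arbitrary, Theorem \ref{main} (A) follows. \qed

\section{Extension of the result to maps of the disk}

We now prove Theorem \ref{main} (B). Let $A=\pi|z|^{2}\in[0,1]$ and $\varphi\in\mathbb{R}/\mathbb{Z}$ be polar coordinates on $\mathbb{D}$. Let $H$ be a function on $N=\mathbb{D}\times\mathbb{R}/\mathbb{Z}$ which vanishes near $\partial N$ and generates $f$. Fix an integer $n$ so large that
\[
\lambda=(n+H)\,dt+A\,d\varphi
\]
is a contact form. Its Reeb flow has return map $f$. The map
\[
(z,t)\mapsto\bigl(ze^{2\pi int},\sqrt{n(1-A)/\pi}\,e^{2\pi it}\bigr)
\]
pulls the standard Liouville form of $\mathbb{C}^{2}$ back to $n\,dt+A\,d\varphi$. So $\lambda$ descends to a contact form on an ellipsoid $Y\cong S^{3}$ (compare \cite{H2}). The torus $\partial N$ collapses to a closed orbit $\gamma_{0}$ of period one.

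We apply Proposition \ref{section} on $Y$, with $\eps_2$ small. All orbits near $\gamma_{0}$ are closed, and their measures tend to $\mu_{\gamma_{0}}$ as they approach $\gamma_0$. If $\gamma_{0}$ occurs in (\ref{hbeq}), we can therefore replace it by a nearby orbit. So we may assume that $K$ lies in the interior of $N$.

\emph{Adjusting $\alpha$ near the boundary.} Near $\gamma_{0}$ the form $\alpha$ is closed. Thus $\alpha=c(n\,dt+d\varphi)+du$ there, where $c=\int_{\gamma_{0}}\alpha$ satisfies $|c-1|\leq\eps_{2}$. Subtract $d(\chi_1(A)u)$, where $\chi_1$ is a cutoff function equal to one near $A=1$. This replaces $\alpha(R)$ by a convex combination of $\alpha(R)$ and $c$. So we may assume that $\alpha=c(n\,dt+d\varphi)$ on a collar $\{A\geq A_{1}\}$ which misses $U_{\delta}$ and the support of $H$.

Choose $A_{1}<A_{2}<A_{3}<1$ with $A_{2}\geq1-\eps_{2}$, and multiply $\alpha$ by $A_{2}/c$. On the collar, replace it by $p(A)\,dt+q(A)\,d\varphi$, where $p$ and $q$ are non-decreasing and
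\[
q=A_{2}\text{ for }A\leq A_{2},\quad q=A\text{ for }A\geq A_{3},\quad p=nA_{2}\text{ for }A\leq A_{3},\quad p=n\text{ near }1.
\]
Now $\alpha$ is a form on $N$ which equals $\lambda$ near $\partial N$. On the collar, $d\alpha=q'\,dA\wedge(d\varphi+p'dt)$.

\emph{The first segment.} Let $\lambda_{s}$ be the segment from $\lambda$ to $(1-\kappa)\alpha+\kappa\lambda$. The forms $d\lambda_{s}$ are positive on the disks. Let $X_{s}$ be as in Lemma \ref{moser}. On the collar we have $(\alpha-\lambda)(X_{s})=p-n$, because $d\varphi(X_{s})=0$ wherever $q\neq A$. Elsewhere we use Proposition \ref{section} (2) and the positive lower bound on $dt(R)$. Altogether $|\dot\lambda_{s}(X_{s})|\leq C\eps_{2}$, where $C$ depends only on $H$ and $n$.

\emph{The second segment.} Let $M=\{A\leq A_{1}\}\setminus\mathrm{int}\,U_{\delta}$, and this time fibre it by $t$. The monodromy is isotopic to the restriction of $f$ to $\{A\leq A_1\}$, blown up at finitely many periodic orbits. That map has zero entropy. Apply Proposition \ref{model}, with the data (\ref{tube}) at the tubes and with $F=A$, $\Omega=dA\wedge d\varphi$ at $A=A_{1}$.

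Multiply $\Omega$ by a small positive constant. Extend $F$ over the collar by $A$, and extend $\Omega$ by $w(A)\,dA\wedge(d\varphi+p'dt)$. Here we choose $w>0$ equal to one near $A=1$ and such that the disks have total $\Omega$-area one. Then $d\alpha$ is a non-negative multiple of $\Omega$ at each point of $N$.

Let $\beta$ be a primitive of $\Omega$. Near $\partial N$ the form $\beta-\lambda$ is closed, and its period on $\partial\mathbb{D}$ is zero. After adding to $\beta$ a multiple of $dt$ and an exact form, we have $\beta=\lambda$ near $\partial N$. Along the segment from $(1-\kappa)\alpha+\kappa\lambda$ to $(1-\kappa)\alpha+\kappa\beta$, the field $X_{s}$ is a convex combination of two fixed vector fields. Hence $|\dot\lambda_{s}(X_{s})|=O(\kappa)$.

At the end of the second segment, the return map is that of $\ker\Omega$. It preserves the Morse--Bott function $F|_{t=0}$. Apply Lemma \ref{moser} to the concatenation of the two segments. We get an integrable $f'\in\Ham$ with $d_{H}(f,f')\leq2C\eps_{2}+O(\kappa)$. We first choose $\eps_{2}$ small and then $\kappa$ small. This proves Theorem \ref{main} (B). \qed

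\section{Construction of a family of ball packings}

In this section we prove Theorem \ref{balls}. We first embed one polydisk over one flow box.

\begin{lem}\label{poly}
Let $\lambda_{s}=\lambda_{0}+s\zeta$, $s\in[0,1]$, be contact forms with $\zeta(R_s)>0$. Let $\Delta\times[0,T]\subset Y$ be an embedded box, with second coordinate $t$, on which $dt(R_s)>0$. Let $D\subset\Delta$ be a closed disk. Suppose that, for every $s$, each $R_{s}$-trajectory starting in $D\times\{0\}$ stays in the box until it reaches $\Delta\times\{T\}$, and that the integral of $\zeta$ along it is at least $h$. Put
\[
a=\min_{s}\int_{D\times\{0\}}d\lambda_{s},\qquad\ell=\int_{\partial D\times\{0\}}|\zeta|.
\]
If $h>2\ell$, then the part of the trace over the box contains a symplectic copy of the product of an open disk of area $a$ and an open rectangle of area $h-2\ell$.
\end{lem}
\begin{proof}[\bf Proof of Lemma \ref{poly}]
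Identify $D$ with $D\times\{0\}$. Choose a function $G_{0}$ on $D$ with $|G_{0}|\leq\ell$ such that $(\zeta-dG_{0})|_{\partial D}$ is a constant multiple of the length element. Define a vector field $S_{s}$ on $D$ by
\[
\iota_{S_{s}}d\lambda_{s}|_D=dG_{0}-\zeta|_D.
\]
If $\int_{\partial D}\zeta\geq0$, then $S_{s}$ is inward pointing or tangent along $\partial D$, and we integrate it forwards from $s=0$. Otherwise it points outwards, and we integrate it backwards from $s=1$. In both cases we get embeddings $j_{s}:D\to D$ such that $\omega_{D}=j_{s}^{*}d\lambda_{s}$ is independent of $s$ and has total area $a$.

Let $X_{s}=R_{s}/dt(R_{s})$, with flow $\phi_{s}^{t}$. Define
\[
\Xi(s,x,t)=\bigl(s,\phi_{s}^{t}(j_{s}x)\bigr),\qquad G(s,x,t)=G_{0}(j_{s}x)+\int_{0}^{t}\zeta(X_{s})\bigl(\phi_{s}^{t'}(j_{s}x)\bigr)\,dt'.
\]
The map $\Xi$ is an embedding. The symplectic form of the trace is $ds\wedge\zeta+d\lambda_{s}$. We claim that
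\[
\Xi^{*}(ds\wedge\zeta+d\lambda_{s})=\omega_{D}+ds\wedge dG.
\]
Both sides are closed, and both have contraction $-\zeta(X_{s})\,ds$ with $\partial_{t}$. They agree on $\{t=0\}$ by the definition of $S_{s}$. This proves the claim.

The function $G$ is strictly increasing in $t$. It is at most $\ell$ at $t=0$ and at least $h-\ell$ at $t=T$. In the coordinates $(x,s,G)$, the domain of $\Xi$ therefore contains $D\times(0,1)\times(\ell,h-\ell)$ with the product form.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{balls}]
Put $\zeta^{n}=\lambda^{n}_{1}-\lambda^{n}_{0}$. Finitely many disjoint flow boxes of $R$ cover $Y$ up to a set of arbitrarily small volume. So it suffices to treat one box $\Delta\times[0,T]$, passing to a further subsequence for each box. We may assume that $R=\partial_{t}$ and that $d\lambda$ is the Euclidean area form on $\Delta\subset\mathbb{R}^{2}$. Put $h(x)=\int_{0}^{T}g(x,t)\,dt$, and let $C$ bound $\int_{\Delta\times\{0\}}|\zeta^{n}|$ for all $n$.

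Let $\kappa,\rho>0$ be small. Choose finitely many disjoint round disks $\Delta_{j}\subset\Delta$, of radii $\rho_{j}\leq\rho$, which cover all but area $\kappa$. For each $n$ and $j$, averaging over the radius gives a concentric disk $D^{n}_{j}$, of radius between $(1-\kappa)\rho_{j}$ and $(1-\kappa/2)\rho_{j}$, such that
\[
\ell^{n}_{j}:=\int_{\partial D^{n}_{j}}|\zeta^{n}|\leq\frac{2}{\kappa\rho_{j}}\int_{\Delta_{j}}|\zeta^{n}|.
\]
Hence $\sum_{j}\pi\rho_{j}^{2}\ell^{n}_{j}\leq2\pi C\rho/\kappa$. Pass to a subsequence along which every $\ell^{n}_{j}$ converges to a number $\ell_{j}$.

Since $v^{n}_{s}\to R$ uniformly, for large $n$ the trajectories starting in $D^{n}_{j}\times\{0\}$ cross the box inside $\Delta_{j}\times[0,T]$. The integral of $\zeta^{n}$ along them is at least $\min_{\Delta_{j}}h-o(1)$. By Lemma \ref{poly}, for all large $n$ in the subsequence the trace contains disjoint open polydisks whose factors have areas
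\[
c(1-\kappa)^{2}\pi\rho_{j}^{2}\qquad\text{and}\qquad\min_{\Delta_{j}}h-2\ell_{j}-\kappa.
\]
We omit those $j$ for which the second number is not positive.

These polydisks do not depend on $n$. If we choose $\kappa$ small and then $\rho$ much smaller, their total volume is at least $c\int_{\Delta}h\,d\lambda$ minus an arbitrarily small error. By Vitali's covering theorem, finitely many disjoint balls fill them up to an arbitrarily small volume. Since $S(\mathcal{B})$ is twice the volume of $\mathcal{B}$, summing over the boxes proves the theorem.
\end{proof}

\end{document}
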